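\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\MM}{\mathcal M}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\SSS}{\mathcal S}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\mathbf f}
\newcommand{\p}{\mathbf p}
\newcommand{\w}{\mathbf w}

\begin{document}

\title[Prime denominators on manifolds]{Prime denominators and an inhomogeneous Jarn\'ik type theorem for non-degenerate manifolds}
\author{Claude}
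\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every point of any smooth non-degenerate submanifold of $\RR^n$ can be simultaneously approximated by rational points with prime denominators to every exponent below $1/n$. This exponent is optimal. We also show that, for exponents close to $1/n$, the Hausdorff dimension of the well approximable points of the manifold does not change when the denominators are confined to an arbitrary set with exponent of convergence one. Both results include curves in every dimension and allow a smooth inhomogeneous function. They follow from a mean square estimate for the integer points near the integer dilates of a curve, which holds beyond the Dirichlet exponent.
\end{abstract}

\maketitle

\section{Introduction}

In the metric theory of simultaneous approximation in $\RR^n$, the arithmetic nature of the denominators is irrelevant and only their number matters. The reason is that the rational points with any one denominator are evenly distributed. Near a submanifold this is no longer true, and the general theorems about manifolds are proved by summing over all denominators in a long interval. Our purpose is to show that near any non-degenerate manifold almost every \emph{individual} denominator behaves as expected, at the scales which metric questions require.

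\subsection{Approximation with restricted denominators}
Throughout, $n\ge2$ and $\|\cdot\|$ denotes the distance to $\ZZ^n$ in the supremum norm. Given a submanifold $\MM\subseteq\RR^n$, an \emph{inhomogeneous function} $\la:\MM\to\RR^n$, a set $\QQ\subseteq\NN$ and $\tau>0$, put
\[
\SSS(\MM,\la,\tau,\QQ):=\{\mathbf y\in\MM:\ \|q\mathbf y+\la(\mathbf y)\|<q^{-\tau}\text{ for infinitely many }q\in\QQ\}.
\]
We call $\QQ$ \emph{thick} if its exponent of convergence is one, that is, if $\sum_{q\in\QQ}q^{-s}=\infty$ for all $s<1$. The set $\mathbb P$ of primes is thick. In the ambient space one has the following special case of the results of \cite{Gal,BF}.

\begin{thm}[Gallagher, Borosh--Fraenkel]\label{classical}
Let $\QQ$ be thick. The set $\SSS(\RR^n,0,\tau,\QQ)$ has full measure if $\tau<1/n$, and has Hausdorff dimension $(n+1)/(\tau+1)$ if $\tau\ge1/n$.
\end{thm}

\subsection{Diophantine approximation on manifolds}
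Smooth will mean $C^\infty$. A smooth manifold $\MM$ of dimension $m$ is \emph{non-degenerate at a point} if the partial derivatives of positive order of a local parametrisation span $\RR^n$ there. It is \emph{non-degenerate} if this holds almost everywhere. Every connected analytic manifold which is not contained in a hyperplane is non-degenerate at all its points.

\subsubsection{Unrestricted denominators}
Kleinbock and Margulis \cite{KM} proved that almost every point of a non-degenerate manifold has simultaneous exponent $1/n$. For planar curves, Badziahin, Harrap and Hussain \cite{BHH} completed the Hausdorff theory of dual approximation with an inhomogeneous function, and they pointed to the simultaneous theory on general manifolds as an open problem. Khintchine's theorem is now known for all non-degenerate manifolds, with any constant shift \cite{Ber,BY,BD}. For dimension we have the following result from \cite{BY}.

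\begin{thm}[Beresnevich--Yang]
Suppose that $\MM$ is everywhere non-degenerate, with derivatives of bounded order spanning $\RR^n$. If $\tau\ge1/n$ is close enough to $1/n$, then
\[
\dim\SSS(\MM,0,\tau,\NN)=\frac{n+1}{\tau+1}-(n-m).
\]
\end{thm}

\subsubsection{One denominator at a time}
When $\QQ=\NN$ and $\la=0$, Dirichlet's theorem supplies approximations with exponent $1/n$. Once the denominators are restricted, even their existence is in question. One needs to find integer points within about $q^{-1/n}$ of the dilate $q\MM$ for prescribed $q$. Fourier analysis counts such points on strongly curved manifolds of large dimension \cite{BVVZ,Sim}.

Curves are much harder. Building on \cite{Hua,HS}, Chen, Srivastava and Technau \cite{CST} obtain the expected upper bound for every $q$ down to distances of about $q^{-4/n^2}$ when $n$ is large. They also show that it fails at smaller distances. So for large $n$ a statement at the distance $q^{-1/n}$ has to allow exceptions.

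\subsubsection{Further remarks}
Restricted approximation in the ambient space is treated in \cite{Har}. Harman and Jones \cite{HJ} and Baier and Ghosh \cite{BG} studied special planar curves and lines, with a prime denominator and one prime numerator, and obtained exponents smaller than that of Dirichlet.

\subsection{Statements}
Our main results carry Theorem~\ref{classical} over to manifolds: the first half for the primes, and the second half for every thick set.

\begin{thm}\label{primes}
Let $\MM\subset\RR^n$ be a smooth non-degenerate manifold and let $\la$ be smooth. Then $\SSS(\MM,\la,\tau,\mathbb P)$ has full measure in $\MM$ if $\tau<1/n$, and measure zero if $\tau>1/n$.
\end{thm}

For example, for almost every real $x$ and every $\ep>0$ there are infinitely many primes $p$ with
\[
\max(\|px\|,\|px^2\|,\dots,\|px^n\|)<p^{-1/n+\ep}.
\]

\begin{thm}\label{jarnik}
There is $c(n)>0$ with the following property. Let $\MM\subset\RR^n$ be a smooth manifold of dimension $m$ which is non-degenerate outside a set of dimension at most $m-1$. Let $\la$ be smooth and let $\QQ$ be thick. Then
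\[
\dim\SSS(\MM,\la,\tau,\QQ)=\frac{n+1}{\tau+1}-(n-m)\qquad\text{for }\ \frac1n\le\tau<\frac1n+c(n).
\]
\end{thm}

Both theorems come from an estimate for curves. Let $I$ be a compact interval, and let $\f,\la$ be smooth maps from a neighbourhood of $I$ to $\RR^n$ with
\begin{equation}\label{wr}
\det(\f',\dots,\f^{(n)})\ne0\quad\text{on }I.
\end{equation}
Fix a smooth $\chi\ge0$ of integral one, supported in $(-1,1)^n$ and positive on $[-\frac12,\frac12]^n$. The function
\[
\Phi_q(x):=K^n\sum_{\mathbf k\in\ZZ^n}\chi\big(K(q\f(x)+\la(x)-\mathbf k)\big)
\]
detects the inequality $\|q\f(x)+\la(x)\|<1/K$, and its expected value is $1$. Given $G\subseteq I$, a \emph{weight of scale $h$} on $G$ is a smooth $g:\RR\to[0,1]$ which is supported in $I$, within $O(h)$ of $G$, and satisfies $g^{(k)}=O_k(h^{-k})$ for all $k$. Put
\[
\vartheta:=2/5\ \text{ if }n\le3,\qquad\vartheta:=0\ \text{ if }n\ge4.
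\]

\begin{thm}\label{variance}
For every $\ep>0$ there is $c=c(n,\ep)>0$ with the following property. For all large $K$ there is $G\subseteq I$ with $|I\setminus G|\le K^{-c}$ such that, if $K^{n-1/2}\le Q\le K^n$ and $g$ is a weight of scale $(QK)^{-1/2}$ on $G$, then
\[
\sum_{Q/2<q\le Q}\Big|\int g\,(\Phi_q-1)\Big|^2\ll K^{n-1/2+\vartheta+\ep}.
\]
\end{thm}

In particular, if $n\ge4$ and $\tau<2/(2n-1)$, then the dilate $q\f(I)$ passes within $q^{-\tau}$ of an integer point for all $q$ outside a set of density zero. The heuristic limit is $\tau=2/(2n-2)$.

\begin{rem}
Theorems~\ref{primes} and~\ref{jarnik} determine an exponent and a dimension. We do not obtain the finer zero--full laws for general approximating functions, and the constants $c$ are not made explicit.
\end{rem}

The idea of discarding a small part of the curve is due to Beresnevich and Yang \cite{BY}, and we use it in the Fourier analytic form of \cite{SST}. The new ingredient is Proposition~\ref{pairs}, an estimate for lattices of rank $2n+1$ attached to \emph{pairs} of points of the curve. Its proof uses the submodularity of covolumes as in \cite{EMM}, the uniqueness of a maximal destabilising subspace as in \cite{Kem}, and an additional unipotent invariance in the spirit of \cite{Shah}.

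\section{Preliminaries}

We use the Vinogradov symbols $\ll$, $\gg$ and $\asymp$, and we write $u_+=\max(u,0)$ and $e(u)=e^{2\pi iu}$. Implied constants and the meaning of `large $K$' may depend on $I$, on bounds for the derivatives of $\f$ and $\la$, and on a lower bound in \eqref{wr}. Exponents do not depend on these data.

\subsection{Hausdorff content and dimension}
Let $\HH^s_\infty(F)$ be the infimum of $\sum|I_j|^s$ over all covers of $F\subseteq\RR$ by intervals. We use two standard facts, from \cite{Fal} and \cite[Theorem~7.7]{Mat} respectively.

\begin{lem}\label{dimfacts}
\textup{(a)} Let $V_k\subseteq I$ be open, $0<s<1$ and $c>0$. Suppose that $\limsup_k\HH^s_\infty(V_k\cap I')\ge c|I'|^s$ for every interval $I'\subseteq I$. Then $\dim\limsup V_k\ge s$.

\textup{(b)} If the fibres of $F\subseteq\RR^{m-1}\times\RR$ over a non-empty open subset of $\RR^{m-1}$ all have dimension at least $s$, then $\dim F\ge m-1+s$.
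\end{lem}

\subsection{Auxiliary lemmas}
The first lemma is a standard case of Selberg's sieve \cite[Chapter~6]{IK}.

\begin{lem}\label{sieve}
Let $0<\eta<1$. Suppose that $a_q\ge0$ and $\sum_{d\mid q}a_q=X/d+O(K^{-10})$ for all $d\le K^\eta$. Then the sum of $a_q$ over the primes $q>K^\eta$ is $\ll_\eta X/\log K+K^{-8}$.
\end{lem}

The second is a version of the usual fibering argument; compare \cite[Appendix~A]{CSTY}.

\begin{lem}\label{fibre}
Outside countably many smooth submanifolds of dimension $m-1$, the points at which $\MM$ is non-degenerate are covered by countably many charts $(x',x)\mapsto\f(x',x)$ in which all the curves $\f(x',\cdot)$ satisfy \eqref{wr}, with uniform bounds.
\end{lem}

\begin{proof}
Let a parametrisation $\f$ be non-degenerate at $0$. For a polynomial curve $\gamma$ with $\gamma(0)=0\ne\gamma'(0)$, let $V_\gamma$ be the space of $\p\in\RR^n$ for which $\p\cdot\f\circ\gamma$ has constant Taylor series at $0$. Suppose that $0\ne\p\in V_\gamma$, and let $\tilde\gamma(x)=\gamma(x)+x^ku$ with $u\in\RR^m$. For large $k$ we have $V_{\tilde\gamma}\subseteq V_\gamma$. The Taylor series of $\p\cdot\f\circ\tilde\gamma$ depends non-trivially on $u$, because some derivative of $\p\cdot\f$ at $0$ is non-zero. So $\p\notin V_{\tilde\gamma}$ for some $u$. We may therefore assume that $V_\gamma=0$.

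Take $x'$ in a hyperplane transversal to $\gamma'(0)$ and use the coordinates $x'+\gamma(x)$. The determinant $\delta(x',x)$ in \eqref{wr} vanishes to finite order in $x$ at the origin. Hence each nearby zero lies in one of the hypersurfaces $\{\partial_x^k\delta=0\ne\partial_x^{k+1}\delta\}$.
\end{proof}

\subsection{Generic points}
Put $T_k(a,t):=\sum_{i=0}^k(a-it)_+$. Consider the two systems $\mathbf g=(1,\f)$ with $k=n$, and $\mathbf g=\f'$ with $k=n-1$. Let $G(K,\eta)$ be the set of $x\in I$ such that for both systems
\begin{equation}\label{generic}
\max\Big(|\p|,\ \max_{0\le i\le k}K^{a-it}|\p\cdot\mathbf g^{(i)}(x)|\Big)\ge K^{T_k(a,t)/(k+1)-\eta}
\end{equation}
for all $a,t\in[0,n+1]$ and all non-zero $\p\in\ZZ^{k+1}$. The next lemma is a form of quantitative non-divergence \cite{KM}.

\begin{lem}\label{nondiv}
For $\eta>0$ there is $c=c(n,\eta)>0$ such that $|I\setminus G(K,\eta)|\le K^{-c}$ for large $K$.
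\end{lem}

Let $\kappa:=n+\frac12$. Let $R(x,y)$ be the number of non-zero $\w=(p_0,\p,\p')\in\ZZ^{2n+1}$ with $|\w|\le K^{1+\eta}$ and
\[
|p_0+\p\cdot\f(x)-\p'\cdot\f(y)|\le K^{1+\eta-2t},\qquad|\p\cdot\f'(x)|,\ |\p'\cdot\f'(y)|\le K^{1+\eta-t}.
\]

\begin{prop}\label{pairs}
Let $\ep>0$, let $\eta$ be small in terms of $n$ and $\ep$, and let $K$ be large. If $\kappa\le2t\le n+1$ and $\mathcal X\subseteq G(K,\eta)$ is $K^{-t}$-separated, then
\[
\sum_{x,y\in\mathcal X}R(x,y)\le K^{\kappa+\vartheta+\ep}.
\]
\end{prop}

Lemma~\ref{nondiv} and Proposition~\ref{pairs} are proved in \S\ref{core}.

\section{Proof of Theorems~\ref{primes}, \ref{jarnik} and \ref{variance}}

In this section $K^{n-1/2}\le Q\le K^n$, $\rho=(QK)^{-1/2}$ and $G=G(K,\eta)$ with $\eta$ small. Fix a smooth $\psi\ge0$ which is supported in $(\frac14,2)$ and equals $1$ on $[\frac12,1]$.

\subsection{Establishing Theorem~\ref{variance}}
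Let $g$ be a weight of scale $h$, where $(QK)^{-1}\le h\le\rho$. Split it into weights $g_j$ supported within $O(h)$ of $h$-separated points $x_j\in G$. Then
\begin{equation}\label{fourier}
\int g\,\Phi_q=\sum_j\sum_{\p\in\ZZ^n}\widehat\chi(\p/K)\int g_j(x)\,e\big(\p\cdot(q\f(x)+\la(x))\big)\,dx.
\end{equation}
Put $\eta'=\eta/4$. Terms with $|\p|>K^{1+\eta'}$ are negligible, that is, smaller than any power of $K$. For the others, when $q\asymp Q$, the derivative of the phase is $q\p\cdot\f'(x_j)+O(K^{\eta'}/h)$. By repeated integration by parts they are negligible unless
\begin{equation}\label{stationary}
|\p\cdot\f'(x_j)|\le K^{2\eta'}/(Qh).
\end{equation}
In that case $\p\cdot\f$ varies by $O(K^{2\eta'}/Q)$ on the support of $g_j$.

Now take $h=\rho=K^{-t}$. Remove the terms $\p=0$, square, and sum against $\psi(q/Q)$. The contribution of $(j,\p,j',\p')$ is $O(Q\rho^2)=O(1/K)$. It is negligible unless $\|\p\cdot\f(x_j)-\p'\cdot\f(x_{j'})\|\le K^{3\eta'}/Q$. So the sum in the theorem is
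\[
\ll1+K^{-1}\sum_{j,j'}R(x_j,x_{j'}).
\]
By Lemma~\ref{nondiv} and Proposition~\ref{pairs}, the theorem holds with $G=G(K,\eta)$ for every sufficiently small $\eta$. \qed

\subsection{Preliminaries for Theorems~\ref{primes} and~\ref{jarnik}}
If we sum over $q$ we can use much shorter intervals.

\begin{lem}\label{mean}
Let $0<\sigma<\frac12$, let $\eta$ be small in terms of $\sigma$, and let $K^{n-1+\sigma}Q^{-2}\le h\le\rho$. For every weight $g$ of scale $h$ on $G$ and every $d\le K^\eta$,
\[
\sum_{d\mid q}\psi(q/Q)\int g\,\Phi_q=\frac Qd\int\psi\int g+O(K^{-10}).
\]
\end{lem}

\begin{proof}
Apply Poisson summation in $q$ to \eqref{fourier}. A frequency $(p_0,\p)$ is negligible unless $|\p|\le K^{1+\eta'}$, \eqref{stationary} holds, and $|p_0/d+\p\cdot\f(x_j)|\le K^{3\eta'}/Q$. Take $K^a=QK$ and $K^t=1/h$. For the vector $(p_0,d\p)$ the left side of \eqref{generic} is then $O(K^{1+2\eta})$, while $T_n(a,t)=2a-t\ge n+1+\sigma$. So this vector is zero.
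\end{proof}

Let $g$ and $g'$ be weights on $G$ of scales $\rho$ and $h:=K^{n-1+\sigma}Q^{-2}$. Choose them equal to $1$ on $G$ except within $O(\rho)$ of the ends of $I$. Lemma~\ref{mean} for $g$ gives
\begin{equation}\label{upper}
\big|\{x\in I:\|q\f(x)+\la(x)\|\le1/(2K)\text{ for some }q\in(Q/2,Q]\}\big|\ll QK^{-n}+K^{-c_0}.
\end{equation}
Taking $\sigma=\frac14$ here, we see that $c_0>0$ can be chosen in terms of $n$ alone.

Now fix $\tau$ with $1/n\le\tau<1/(n-\frac1{10})$, and let $K=CQ^\tau$ with $C$ a large constant. Since $\QQ$ is thick, the set $\mathcal A=\QQ\cap(Q/2,Q]$ has $Q^{1-o(1)}$ elements along a sequence $Q\to\infty$. For these $Q$ define
\[
d\mu:=\frac{gg'}{\#\mathcal A}\sum_{q\in\mathcal A}\Phi_q\,dx.
\]
We claim that for some $c_1>0$ and all intervals $I'\subseteq I$,
\begin{equation}\label{mu}
\mu(I')=|I'|+O(K^{-c_1}),\qquad\mu(I')\ll(|I'|+h)\,Q/\#\mathcal A.
\end{equation}
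If $g'$ is omitted, the first estimate follows from Theorem~\ref{variance} and Cauchy's inequality, on smoothing the indicator of $I'$ at scale $\rho$. To restore $g'$, apply Lemma~\ref{mean} to $g$ and to $gg'$ and subtract. This shows that the mass removed is $\ll K^{-c}Q/\#\mathcal A$. The second estimate is Lemma~\ref{mean} for the product of $g'$ with a smooth majorant of the indicator of $I'$.

When $\QQ=\mathbb P$ we can apply Lemma~\ref{sieve} to the same weight. This saves a factor $\log Q$ and gives
\begin{equation}\label{muprime}
\mu(I')\ll_\sigma|I'|+h.
\end{equation}

\subsection{Establishing the upper bounds}
Work in a chart from Lemma~\ref{fibre}, and let $\tau>1/n$ be close to $1/n$. Let $V_Q$ be the set of points with $\|q\f+\la\|<q^{-\tau}$ for some $q\in(Q/2,Q]$. On the $Q^{-1-\tau}$-neighbourhood of $V_Q$ the same inequality holds up to a constant. By \eqref{upper} with a suitable $K\asymp Q^\tau$, and by Fubini's theorem, this neighbourhood has measure $\ll Q^{1-n\tau}$. So $V_Q$ is covered by $O(Q^{1-n\tau+m(1+\tau)})$ balls of radius $Q^{-1-\tau}$. Summing over dyadic $Q$ gives the upper bound in Theorem~\ref{jarnik} and the second assertion of Theorem~\ref{primes}.

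\subsection{Establishing the lower bounds}
By Lemma~\ref{fibre}, Lemma~\ref{dimfacts}(b) and Fubini's theorem, it suffices to treat a curve satisfying \eqref{wr}.

For Theorem~\ref{primes} take $\tau=1/n$. By \eqref{mu} and \eqref{muprime}, the $h$-neighbourhood of the support of $\mu$ fills a proportion $\gg_\sigma1$ of any fixed interval once $Q$ is large. By Lebesgue's density theorem, almost every $x$ lies in infinitely many of these neighbourhoods. At each point of such a neighbourhood there is a prime $q\asymp Q$ with
\[
\|q\f(x)+\la(x)\|\ll K^{-1}+Qh\ll Q^{-(1-\sigma)/n}.
\]
As $\sigma$ is arbitrary, Theorem~\ref{primes} follows.

For Theorem~\ref{jarnik} let $0<s<\frac{n+1}{\tau+1}-(n-1)$. If $\sigma$ is small then $h(QK)^s$ is at most a negative power of $K$. Let $\mu'$ be the convolution of $\mu$ with the uniform probability measure on $[0,1/(QK)]$. As $C$ is large, $\mu'$ is carried by the open set $V$ on which $\|q\f+\la\|<q^{-\tau}$ for some $q\in\mathcal A$. By \eqref{mu}, an interval of length $u$ has $\mu'$-measure
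\[
\ll\begin{cases}u&\text{if }u\ge K^{-c_1},\\ K^{o(1)}u&\text{if }h\le u<K^{-c_1},\\ K^{o(1)}h\min(1,QKu)&\text{if }u<h.\end{cases}
\]
In the last two cases this is $o(u^s)$. Hence $\HH^s_\infty(V\cap I')\gg|I'|^s$ for every fixed interval $I'$ and large $Q$, and Lemma~\ref{dimfacts}(a) completes the proof. \qed

\section{Proof of Proposition~\ref{pairs}}\label{core}

A large value of $R(x,y)$ comes from a rational subspace of small covolume. We shall bound this covolume from below in terms of the number of pairs $(x,y)$ at which it occurs. The method is a maximum principle. We place the desired inequality in a family and take its worst violation. We then show that the violation becomes no smaller when the scales are made slightly coarser.

Only exponents matter, so it is convenient to pass to an ultraproduct; see \cite{Gol} for saturation and Loeb measure. Suppose that Lemma~\ref{nondiv} or Proposition~\ref{pairs} fails. Take a sequence of counterexamples with $c\to0$ or $\eta\to0$ respectively, and with $K$ growing rapidly. In the ultraproduct $K$ is unlimited. The length of $I$, the derivatives of $\f$ of standard order and the reciprocal of the determinant \eqref{wr} are all at most $K^{o(1)}$.

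\subsection{Covolumes}
Consider the hyperreals bounded by a standard power of $K$, modulo those smaller than every such power. They form an ordered field with the real valuation $v(u)=-\operatorname{st}\log_K|u|$. Let $\OO=\{v\ge0\}$, and denote reduction to the ordered residue field by a bar. The valuation of a vector or a polynomial is the least valuation of its coefficients.

A \emph{body} is a finitely generated submodule $C\subseteq\OO^N$ of rank $N$. Let $\Lambda\subseteq\ZZ^N$ be an internal lattice of polynomially bounded covolume, spanning the subspace $W$. Define $\ell(\Lambda,C)$ as the valuation of the determinant of an $\OO$-basis of $W\cap C$ with respect to a basis of $\Lambda$. Thus $K^\ell$ is the covolume of $\Lambda$ measured by $C$. If $\Lambda=W\cap\ZZ^N$ we write $\ell(W,C)$. Determinants are multiplicative in exact sequences, and $\ell$ does not increase when the lattice or the body grows. Hence
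\begin{equation}\label{submod}
\ell(W+W',C+C')+\ell(W\cap W',C\cap C')\le\ell(W,C)+\ell(W',C').
\end{equation}

Our bodies have the form $C=\{\w\in\OO^N:l_i(\w)\in\OO\text{ for all }i\}$, with finitely many linear forms $l_i$. Let $\Gamma$ be the image of $W\cap C$ under $\w\mapsto(\w,(l_i(\w)))$, and let $\Pi$ be its Pl\"ucker vector, so that $v(\Pi)=0$. Put
\[
\mathcal L^+=\{g:(\w,g)\in\overline\Gamma\text{ for some }\w\},\qquad\mathcal L^-=\{g:(0,g)\in\overline\Gamma\}\subseteq\mathcal L^+.
\]
If the $l_i$ undergo a linear substitution which takes $\Pi$ to $\Pi'$, then $\ell$ changes by $-v(\Pi')$. In particular, on replacing $l_i$ by $K^{c_i}l_i$ we obtain a convex piecewise linear function of $(c_i)$ with integer slopes. For small $c_i$ the change is
\begin{equation}\label{derivative}
\max_\Sigma\sum_{i\in\Sigma}c_i ,
\end{equation}
where $\Sigma$ runs over the sets of indices $i$ that occur together in a non-zero coordinate of $\overline\Pi$. The coordinates in such a set $\Sigma$ are independent on $\mathcal L^+$, and they separate the points of $\mathcal L^-$.

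\subsection{Configurations}
Let $N=2n+1$, $z=(x,y)$ and $t_x,t_y>0$. For $\w=(p_0,\p,\p')$ let $F_\w(\xi,\zeta)$ be the Taylor polynomial of
\[
p_0+\p\cdot\f(x+K^{-t_x}\xi)-\p'\cdot\f(y+K^{-t_y}\zeta),
\]
of a standard degree so large that the remainder plays no role. For $0\le a\le n+1$ put
\[
C_z(a):=\{\w\in\OO^N:v(F_\w)\ge a\}.
\]
We write $t_1\le t_2$ for the numbers $t_x,t_y$ in increasing order, and refer to the corresponding variables as \emph{sides} $1$ and $2$.

The forms $l_i$ are the coefficients of $K^aF_\w$. So $\mathcal L^\pm$ consist of sums of a polynomial in $\xi$ and a polynomial in $\zeta$. Their degree on side $i$ is at most
\[
J_i:=\min(n,\lfloor a/t_i\rfloor),
\]
because by \eqref{wr} the derivatives of order above $n$ are $\OO$-combinations of the first $n$.

A point $z'=z+(K^{-t_x}Z_x,K^{-t_y}Z_y)$ is \emph{at distance $\delta$} from $z$ if $v(Z)=-\delta$. Its \emph{direction} is the reduction of $K^{-\delta}Z$.

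\begin{lem}\label{invariance}
Given $W$, $z$ and $a$, there is $\delta_0>0$ with the following property. If $z'$ has distance $\delta\in(0,\delta_0)$ and direction $u$, and $\ell(W,C_{z'}(a))=\ell(W,C_z(a))$, then $\partial_u\mathcal L^+\subseteq\mathcal L^-$.
\end{lem}

\begin{proof}
Let $\partial_\xi,\partial_\zeta$ act by $(\w,g)\mapsto(0,\partial g)$, and as derivations on the exterior power. They are commuting nilpotent operators on the module $B$ of multivectors with coefficients in $\OO$. Let $M\subseteq B$ be the smallest invariant submodule containing $\Pi$. By the theory of elementary divisors there is $\delta_1>0$ such that
\[
K^sM\cap B\subseteq M+K^{s-\delta_1}B\qquad\text{for all }s\ge0.
\]
Let $T=\exp\partial_Z$. The hypothesis says that $T\Pi\in B$, and so $TM\subseteq B$. Also $TM\subseteq K^{O(\delta)}M$ and $TB\subseteq K^{O(\delta)}B$. Hence $T^kM\subseteq M+K^{O(\delta)-\delta_1}B\subseteq B$ for bounded $k$ and small $\delta$. Since $\partial_Z=\log T$ is a polynomial in $T$, we get $\partial_Z\Pi\in B$. Thus $\partial_u\overline\Pi=0$, which means that $\overline\Gamma$ is invariant under $\partial_u$.
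\end{proof}

A \emph{plain configuration} consists of the following data:
\begin{itemize}
\item real numbers $t_x,t_y,a$ with $0<2t_1\le2t_2\le a\le n+1$;
\item a non-empty internal set $A\subseteq G\times G$ with at most one point in each rectangle of the $K^{-t_x}\times K^{-t_y}$ grid;
\item an internal family of rational subspaces $W_z$, $z\in A$, of dimension $r$, such that $\ell:=\ell(W_z,C_z(a))$ does not depend on $z$.
\end{itemize}
We put
\[
H:=-v(\#A),\qquad E:=t_1+t_2-H\ge0,\qquad\varrho:=r/\kappa\in[0,2]\setminus\{1\}.
\]
By the pigeon-hole principle, any further exponent depending internally on $z$ can be made constant without changing $H$. We do this without comment.

\subsection{The maximum principle}\label{maxprin}
Suppose that we wish to prove $\ell\ge L$ in a closed region of parameters. Here $L$ will be convex in $\varrho$, non-increasing in $E$, and upper semicontinuous wherever the inequality could fail. Assume that it fails by $3\gamma>0$ for some configuration. Choose $t_*$ and $\ep_0$ positive and small in terms of $\gamma$ and that configuration. Among the configurations with $t_1\ge t_*$, maximise
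\[
L-\ell+\ep_0(\varrho^2-t_1-t_2).
\]
By saturation the maximum is attained. A maximiser has $L-\ell\ge\gamma$, and it remains a maximiser when $A$ is replaced by an internal subset of positive Loeb measure.

\subsubsection*{Uniqueness}
We may assume that $W_z=W_{z'}$ whenever $z,z'\in A$ are at distance at most some small standard $\delta>0$. Indeed, the two bodies then agree up to a factor $K^{O(\delta)}$. Suppose that $W_z\ne W_{z'}$. By \eqref{submod}, the convexity of $L$ and the strict convexity of $\varrho^2$, one of $W_z+W_{z'}$ and $W_z\cap W_{z'}$ exceeds the maximum at $z$ by a fixed amount. So the internal set of such $z$ is null, and we remove it.

\subsubsection*{Moves}
A \emph{move} changes the parameters by a small multiple of a rational vector, and we write $\Delta$ for rates of change. If the grid becomes coarser, we keep one point in each occupied rectangle. A move is \emph{good at $z$} if it stays in the region and has either $\Delta(L-\ell)\ge0>\Delta(t_1+t_2)$, or $\Delta(L-\ell)>0=\Delta(t_1+t_2)$. Countably many moves and step sizes suffice. Hence \emph{the points of a maximiser which admit a good move form a null set}.

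To control $E$ in a move, let $\Omega$ be the space of directions $u$ with $\partial_u\mathcal L^+\subseteq\mathcal L^-$ at $z$. Call side $i$ \emph{free} if its coordinate direction lies in $\Omega$, and \emph{fixed} otherwise. Call $z$ \emph{isolated} if $A$ has no points at arbitrarily small positive distance from $z$. If $\Delta t_1,\Delta t_2\le0$ then
\begin{equation}\label{E}
\Delta E\le0\ \text{ always},\qquad\Delta E\le\Delta t_i\ \text{ if side $i$ is fixed},
\end{equation}
\begin{equation}\label{E2}
\Delta E\le\Delta t_1+\Delta t_2\ \text{ if $z$ is isolated, in particular if }\Omega=0.
\end{equation}
The first bound is trivial. If side $i$ is fixed, then by uniqueness and Lemma~\ref{invariance} a rectangle about $z$ which is slightly enlarged on side $i$ still contains only $K^{o(1)}$ points of $A$. So this enlargement does not reduce $H$, which gives the second bound. The third follows in the same way.

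\subsection{Establishing Lemma~\ref{nondiv}}
Use the same construction in one variable, with $F_\p$ the Taylor polynomial of $\p\cdot\mathbf g(x+K^{-t}\xi)$. Allow all $a,t\in[0,n+1]$ and all $A\subseteq I$ with $H=t$. A failure of the lemma gives a configuration with $r=1$ which violates
\[
\ell\ge L:=rT_k(a,t)/(k+1).
\]
By \eqref{wr} we always have $\ell\ge r(a-kt)$. So a violation has $t>0$, and a maximiser has $t>t_*$. Since $H$ can never exceed $t$, almost no point of the maximiser is isolated. Thus $\partial_\xi\mathcal L^+\subseteq\mathcal L^-$.

Write $b(j)=j(j+1)/2$. Let $\nu$ be the largest degree in $\mathcal L^+$, with $\nu=0$ if $\mathcal L^+=0$. Then $\mathcal L^-$ contains all polynomials of degree below $\nu$. The move $\Delta t=-1$, $\Delta a=-\nu$ has $\Delta\ell\le-b(\nu)\le\Delta T_k$. As $r\le k+1$, it is good. This contradiction proves the lemma. \qed

\medskip
From now on $\eta$ is infinitesimal. Put
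\[
X_i:=\sum_{k=1}^n(a-kt_i)_+,\qquad Y:=a+X_1+X_2.
\]
Let $L[u_0,u_1,u_2]$ be the function of $\varrho$ which takes these values at $0,1,2$ and is linear in between.

Project $W\cap\ZZ^N$ to the $n$ coordinates belonging to side $1$. Let the image have rank $r_1\le n$ and the kernel rank $r_0=r-r_1$. Apply \eqref{generic} and Minkowski's theorem to each of them, using $\f'$ for the image and $(1,\f)$ for the kernel. This gives
\begin{equation}\label{marg0}
\ell\ge\frac{r_1X_1}n+\frac{r_0T_n(a,t_2)}{n+1}.
\end{equation}
Suppose that $0\le X\le X_1$, $T\le T_n(a,t_2)$ and $(n+1)X\le nT$. With $X$ and $T$ in \eqref{marg0}, the worst case is $r_1=\min(r,n)$. Since $(r-n)/(n+1)\ge\varrho-1$, we obtain
\begin{equation}\label{marg}
\ell\ge L[0,X,X+T].
\end{equation}

\subsection{The basic moves}
At every point of a plain maximiser one of the following situations occurs. The bounds for $\Delta\ell$ follow from \eqref{derivative}, in which the coefficient of degree $k$ on side $i$ has $c=\Delta a-k\Delta t_i$.

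\smallskip\noindent\textbf{(M0)} \emph{The variable of some free side $i$ does not occur in $\mathcal L^+$.} Take $\Delta t_i=-1$ and change nothing else. Then $\Delta\ell\le0$.

\smallskip\noindent\textbf{(M1)} \emph{The space $\Omega$ is spanned by coordinate directions, and \textup{(M0)} fails.} On a free side let $\mu_i\ge1$ be the largest degree occurring. Then $\mathcal L^-$ contains all powers of that variable below $\mu_i$. On a fixed side choose any integer $\mu_i\in[1,J_i]$. Take $\Delta a=-1$ and $\Delta t_i=-1/\mu_i$. Then
\[
\Delta\ell\le\sum_{\text{fixed}}\frac{b(J_i-\mu_i)}{\mu_i}-\sum_{\text{free}}\frac{b(\mu_i-1)}{\mu_i}-\iota,\qquad\Delta E\le-\sum_{\text{fixed}}\frac1{\mu_i},
\]
where $\iota=1$ if there is a free side and $\iota=0$ otherwise.

\smallskip\noindent\textbf{(M2)} \emph{The space $\Omega$ is spanned by one vector $u$ with both coordinates non-zero.} Take $\Delta t_1=\Delta t_2=-1$ and $\Delta a=-\mu$, so that $\Delta E\le-1$. Let $p_k^\pm$ be the dimensions of the quotients of $\mathcal L^\pm$ filtered by degree. Then $p_k^-\ge p_{k+1}^+$ for $k\ge1$, and partial summation in \eqref{derivative} gives
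\[
\Delta\ell\le\sum_{k>\mu}(k-\mu)p_k^+-\sum_{k<\mu}(\mu-k)p_k^-.
\]
Let $\nu$ be the largest degree in $\mathcal L^+$. Let $\nu'$ be the largest $k$ with $p_k^+=2$, or $0$ if there is none. There are three possibilities.
\begin{itemize}
\item[(i)] If $\nu\le1$, take $\mu=1$. Then $\Delta\ell\le0$.
\item[(ii)] If $\nu\ge2$ and $1\in\mathcal L^-$, take $\max(2,\nu')\le\mu\le\min(\nu,J_2)$. Then $\Delta\ell\le b(\nu-\mu)-b(\mu)$. If $\mu=\nu'$, a further $b(\mu-1)$ may be subtracted.
\item[(iii)] If $\nu\ge2$ and $1\notin\mathcal L^-$, then the leading form of each non-constant element of $\mathcal L^+$ vanishes at $u$. So $\nu'=0$ and $\nu\le J_2$. For $1\le\mu\le\nu$ we have $\Delta\ell\le b(\nu-\mu)-b(\mu-1)$.
\end{itemize}

All these moves preserve $J_1$ and $J_2$. With $\mu_i=\Delta a/\Delta t_i$ they satisfy
\[
\Delta X_i=\big(b(J_i-\mu_i)-b(\mu_i-1)\big)|\Delta t_i|.
\]
If $t_1=t_2$, we take side $1$ to be a side whose scale decreases fastest.

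\begin{lem}\label{leveltwo}
Let $J_1=J_2=2$. Let $P=B_0a-B_1t_1-B_2t_2-B_3E$, where $B_1,B_2\ge0$, $B_3\ge1$ and
\[
B_0\le1+\sum_{i=1,2}\min\Big(B_i,\frac{B_i+1}2\Big),\qquad B_0\le B_1+B_2+2B_3-2.
\]
Then $\Delta(P-\ell)\ge0$ in \textup{(M0)}, in \textup{(M1)} with $\mu_i=1$ on fixed sides, and in \textup{(M2)(i),(ii)}. In \textup{(M2)(iii)}, writing $B=B_1+B_2+B_3$, the rate $\Delta(P-\ell)$ is at least $B-1-B_0$ if $\mu=1$, and at least $B+1-2B_0$ if $\mu=2$.
\end{lem}

\begin{proof}
(M0) is clear. In (M1) the rate is at least $\iota-B_0$ plus one term for each side. This term is $B_i$ or $(B_i+1)/2$ for a free side, and $B_i+B_3-1$ for a fixed side. In (M2) the rate is at least $B-\mu B_0-\Delta\ell$. Here $B_0\le B$ and $2B_0\le B+3$ by hypothesis, and $\Delta\ell\le-3$ in (ii).
\end{proof}

We now prove three inequalities, each of which is used in the next. Put
\begin{align*}
V^\sharp&=5a-3t_1-3t_2-\tfrac52E,&U^\sharp&=\min\big(\tfrac{17}{10}a-\tfrac7{10}t_1-2E,\ \tfrac12(V^\sharp-E)\big),\\
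V&=4a-t_1-3t_2-E,&U&=\min\big(2a-2t_2-E,\ \tfrac32a-\tfrac12t_2-\tfrac32E\big).
\end{align*}
For plain configurations with $2t_2\le3t_1$ the inequalities are
\begin{align*}
\textbf{Case I:}&\qquad\ell\ge L[-E,U^\sharp,V^\sharp];\\
\textbf{Case II:}&\qquad\ell\ge L[-E,U,V]-\vartheta;\\
\textbf{Case III:}&\qquad\ell\ge\varrho\,(a-E-\vartheta)\quad\text{if }a\le3t_1.
\end{align*}
The form $-E$, and each linear form appearing in $U^\sharp,V^\sharp,U,V$, satisfies the hypotheses of Lemma~\ref{leveltwo}. Also $2U\le V-E$, so all three bounds are convex in $\varrho$.

\subsection{Establishing Case I}
Write $J=J_1$ and $X_*=(X_1+X_2)/2$. In the region
\begin{equation}\label{region}
(n+1)X_1\le n(a+X_2),
\end{equation}
with no condition on $t_2/t_1$, we shall prove that
\begin{equation}\label{caseI}
\ell\ge L:=L\big[-E,\ \min(X_1+S,\,X_*+S'),\ Y-\tfrac52E\big].
\end{equation}
If $J=2$, the numbers $S,S'$ are defined so that $X_1+S$ and $X_*+S'$ are the two forms in $U^\sharp$. If $J\ge3$, we put
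\[
\beta=1+b(J-2),\qquad S=\beta\big(\tfrac85t_1-\tfrac3{10}a-E\big),\qquad S'=\tfrac J2t_1-\big(\tfrac\beta2+\tfrac J4\big)E.
\]
Since $S'\le\frac12a-\frac74E$, the function $L$ is convex. By \eqref{marg}, $L-\ell\le S_+$.

For $J\ge3$, the inequality $S>0$ forces $J\le5$ and $E<(\frac85-\frac3{10}J)t_1$. Both $S$ and $S'$ are continuous at $a=3t_1$. At $a=4t_1$ and $a=5t_1$, if $J$ increases, then $S'$ jumps by $\frac12t_1-\frac54E$ and $\frac12t_1-\frac74E$ respectively. Where $S>0$ these jumps are positive, and $S$ also jumps upwards. So the maximum principle applies.

Take a maximiser. Since $\gamma\le S\le7t_1$, we have $t_1>t_*$. Equality in \eqref{region} would give $\ell\ge\varrho Y/2\ge L$ by \eqref{marg0}, so \eqref{region} is strict. We also have $J\le2J_2$, because $J=5$ and $J_2=2$ would give $X_1\ge2a>a+X_2$.

If $J=2$, Lemma~\ref{leveltwo} provides a good move at every point, with $\mu=1$ in (M2)(iii). So let $J\in\{3,4,5\}$, and correspondingly $\beta\in\{2,4,7\}$. We need $\Delta(P-\ell)\ge0$ for three forms $P$: the form $X_1+S$, the form $X_*+S'$, and the \emph{end form}. The end form is $-E$ if $\varrho<1$, and $Y-\frac52E$ if $\varrho>1$. Substituting the three values of $J$ shows that
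\begin{equation}\label{table}
\mu+b(J-\mu)\ge\beta\big(\tfrac85-\tfrac3{10}\mu\big)\qquad\text{for integers }0\le\mu\le J.
\end{equation}
For (M0) the three inequalities follow from \eqref{table} with $\mu=0$ and from $b(J)\ge J$.

\subsubsection{The move \textup{(M1)}}
On a fixed side take $\mu_i=J_i-1$ if $\varrho<1$, and $\mu_i=2$ if $\varrho>1$.

\emph{The end form.} If $\varrho<1$, then $\Delta\ell\le-\Delta E$ directly. If $\varrho>1$ and $k$ sides are fixed, then $\Delta(Y-\frac52E-\ell)\ge\iota-1+\frac34k\ge0$.

\emph{The form $X_1+S$.} The contribution of side $2$ is non-negative. If side $2$ is fixed, it is $(\beta-b(J_2-\mu_2))/\mu_2$. If side $1$ is free, the remaining terms have a non-negative sum by \eqref{table}. If side $1$ is fixed, it contributes
\[
\big(\tfrac3{10}\beta(\mu_1-2)-b(\mu_1-1)\big)/\mu_1.
\]
This is at least $-\frac35$, so it is covered by $\iota$ when side $2$ is free. When side $2$ is fixed, its contribution is at least $b(\mu_1-1)/\mu_1$, which is again enough.

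\emph{The form $X_*+S'$.} Apart from the terms $\iota-J/(2\mu_1)$, a free side contributes $(b(J_i-\mu_i)+b(\mu_i-1))/(2\mu_i)$, and a fixed side contributes at least $J/(4\mu_i)$. If side $1$ is free, use $b(J-\mu)+b(\mu-1)+2\mu\ge J$. If only side $2$ is free, use $J\le4\mu_1$. If both sides are fixed, use $\mu_2\le\mu_1$.

\subsubsection{The move \textup{(M2)}}
Here $\Delta S\ge\frac3{10}\beta(\mu-2)$ and $\Delta S'\ge\frac\beta2-\frac J4>0$. In (i) we have $\Delta X_1=b(J-1)\ge\frac3{10}\beta$ and $\Delta X_2\ge1$, which suffices. In (ii) and (iii) take the largest permitted $\mu$ if $\varrho<1$, and the least permitted $\mu\ge2$ if $\varrho>1$.

In (iii) we have $\Delta\ell\le\Delta X_2\le\Delta X_1$. In (ii) we have $\Delta\ell\le\Delta X_1-\mu$ and $\Delta X_1-\Delta X_2\le\beta-1$. This deals with $X_1+S$ and $X_*+S'$. If $\varrho<1$ then $\Delta\ell\le0$, where in (ii) we use $J\le2J_2$. If $\varrho>1$ then $\Delta(Y-\ell)$ is at least $-1$ in (ii) and at least $-2$ in (iii), while $-\frac52\Delta E\ge\frac52$.

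So every point admits a good move, and \eqref{caseI} is proved.

\subsubsection{Conclusion}
Let $2t_2\le3t_1$. If \eqref{region} fails, then \eqref{marg0} gives $\ell\ge\frac56\varrho(a+X_2)$. This is at least $\varrho V^\sharp/2$, since $a+X_2\ge3a-3t_2\ge\frac32(2a-3t_1)$. Case~I follows by convexity.

Suppose that \eqref{region} holds. If $J=2$, Case I is \eqref{caseI}. If $J\ge3$, then $X_1\ge3a-6t_1$ shows that the first form in $U^\sharp$ is at most $X_1+2S/\beta$. For $S\le0$ we may therefore use \eqref{marg}. For $S>0$ we have $S'\ge\frac32t_1-\frac74E$, and so $X_*+S'\ge\frac12(V^\sharp-E)$. Case~I then follows from \eqref{caseI}.

\subsection{Preliminaries for Case II}
Lemma~\ref{leveltwo} handles all the forms of Case II with one exception: $V-\ell$ may decrease at rate $2$ in (M2)(iii). In that situation the functions $F_\w$ are unusually small along a common curve. We enlarge the class of configurations so as to record this.

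Put $\omega=3t_1-a$. A \emph{curve} is a polynomial $\varphi=\sum_{k\le N_0}\varphi_k\xi^k$ over $\OO$ such that $\varphi_1$ is a unit and $v(\varphi_k)\ge(k-1)\omega_+$. For $a\le\alpha\le n+1$ put
\[
R_\w(\xi)=F_\w(\xi,\varphi(\xi)),\qquad C_z(a,\alpha,\varphi)=\{\w\in C_z(a):v(R_\w)\ge\alpha\},\qquad d=\alpha-a.
\]
A general configuration uses these bodies, with $\varphi$ depending internally on $z$. It is plain when $d=0$. We shall prove that
\begin{equation}\label{caseII}
\ell\ge L:=L[-E,U,V+d]-\vartheta\qquad\text{if }2t_2\le3t_1.
\end{equation}
After fixing a violation by $3\gamma$, we may suppose that $N_0\ge2+3(n+1)/\gamma$.

If $F_\w$ involves only one variable then $v(R_\w)=v(F_\w)$, because $\overline\varphi$ is not constant. So \eqref{marg0} holds with $T_n(\alpha,t_2)$ in place of $T_n(a,t_2)$. Hence
\begin{equation}\label{marg2}
\ell\ge L[0,X,X+T+T^+],
\end{equation}
where
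\[
X=2a-3t_1,\qquad T=3a-3t_2,\qquad T^+=3d+\sum_{k=3}^n(\alpha-kt_2)_+.
\]

For $\w\in C_z(a,\alpha,\varphi)$ let $g_\w$ and $r_\w$ be the reductions of $K^aF_\w$ and $K^\alpha R_\w$. Suppose that $\omega>0$. A coefficient of $F_\w$ of degree $i$ has valuation at least $a+(i-2)_+\omega$. The coefficient of $\xi^k$ in $\varphi^i$ has valuation at least $(k-i)_+\omega$. Therefore
\begin{equation}\label{degree}
\deg r_\w\le j+2,\qquad\text{where }j:=\lfloor d/\omega\rfloor.
\end{equation}

\begin{lem}\label{unique}
The uniqueness statement of \S\ref{maxprin} holds for a maximiser of \eqref{caseII} with $d>0$, $\varrho>1$ and $\omega>0$.
\end{lem}

\begin{proof}
We may assume that all the slopes $\varphi_1$ have the same sign. Let $z,z'$ be at distance at most $\delta$. Decrease $t_x,t_y$ by $\delta$, $a$ by $2\delta$, and $\alpha$ by a large multiple of $\delta$. This enlarges both bodies and allows us to centre them at $z$. So at a cost of $O(\delta)$ we may suppose that they are $C=C_z(a,\alpha,\varphi)$ and $C'=C_z(a,\alpha,\varphi')$. Put $s=(d-v(\varphi-\varphi'))_+$. We claim that
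\[
C+C'\subseteq C_z(a,\alpha-s,\varphi),\qquad C\cap C'\subseteq C_z(a+s,\alpha,\varphi).
\]
The first inclusion is clear. For the second, let $P(\zeta)$ be the non-constant part of $F_\w$ in the variable $\zeta$. Then
\[
v(P(\varphi)-P(\varphi'))=v(P)+v(\varphi-\varphi').
\]
If $\overline\varphi=\overline{\varphi'}$, this follows from Taylor's formula. Otherwise the two reductions are distinct linear maps with slopes of the same sign. They then differ by an affine map of infinite order, which preserves no non-constant polynomial. So for $\w\in C\cap C'$ we get $v(P)\ge a+s$, and then $v(F_\w)\ge a+s$. This proves the claim.

Let $\varrho_+$ and $\varrho_-$ be the normalised dimensions of $W_z+W_{z'}$ and $W_z\cap W_{z'}$. Passing to the first body lowers $L(\varrho_+)$ by at most $s$. Passing to the second raises $L(\varrho_-)$ by at least $s\min(\varrho_-,1)$. The slope of $L$ jumps by at least $d\ge s$ at $\varrho=1$, so
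\[
L(\varrho_+)+L(\varrho_-)-2L(\varrho)\ge s(1-\varrho_-)_+.
\]
The three changes have a non-negative sum. We conclude from \eqref{submod} as before.
\end{proof}

\begin{lem}\label{extend}
Let $\omega>0$ and $M:=W\cap C_z(a)\subseteq C_z(a,\alpha,\varphi)$. Suppose that $r_\w$ is constant for all $\w\in M$, and that some $\w_1\in M$ has $v(\w_1)>0$, $\deg g_{\w_1}=1$ and $r_{\w_1}=0$. Then the move $\Delta t_1=\Delta t_2=-1$, $\Delta a=-2$, $\Delta\alpha=0$ has $\Delta\ell\le-1$. It is good for \eqref{caseII} if $\Delta E\le-1$.
\end{lem}

\begin{proof}
After a small step $\delta$, the rescaled $\varphi$ is again a curve. The new body contains both $M$ and $K^\delta\w_1$. Since $\w_1$ is primitive in $M$, we get $\Delta\ell\le-1$. We can now use the last bound in Lemma~\ref{leveltwo}, and $\Delta d=2$ makes up the loss in $V$.
\end{proof}

\subsection{Establishing Case II}
Take a maximiser of \eqref{caseII} and put $S=U-X$. By \eqref{marg2}, $\gamma+\vartheta\le S\le t_1$. In particular $t_1>t_*$ and $\varrho<2$. If $\varrho<1$ then $L$ does not depend on $d$, so we may assume that $d=0$.

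In the numerical estimates below we divide all exponents by $t_1$. If $n\le3$ then $t_1\le2$, so $\vartheta$ becomes a number $\vartheta'\ge\frac15$. If $n\ge4$ then $\vartheta'=0$. Put $D=X+T-V=1-\omega+E$. Let $S_1$ and $S_2$ be the two forms in $U^\sharp$, each minus $X$. Then $S_1=\frac75+\frac3{10}\omega-2E$, and the second form in $U$ gives
\begin{equation}\label{S1}
0<S\le1+\tfrac12\omega-\tfrac32E,\qquad S_1\ge\tfrac43S+\tfrac1{15}-\tfrac{11}{30}\omega.
\end{equation}

\subsubsection{Plain maximisers}
Suppose first that $\omega\le0$. Then \eqref{S1} gives $D\ge\frac52E$ and $S_1\ge S$. Hence $V\le V^\sharp$ and $U\le U^\sharp$, contradicting Case~I.

If $\omega>0$, Lemma~\ref{leveltwo} gives a good move except in (M2)(iii). There, choose $g\in\mathcal L^+$ of degree $2$. The elements of $\mathcal L^-$ of degree at most one are the multiples of $\partial_ug$, and $\partial_u^2g=0$. So every element of $\mathcal L^+$ is constant on the line $\partial_ug=0$, which has direction $u$. Lift this line to a curve $\varphi$, and lift $(0,\partial_ug)\in\overline\Gamma$ to a vector $\w_1$. Lemma~\ref{extend} now gives a good move.

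\subsubsection{First reductions when $d>0$}
We are left with $d>0$ and $\theta:=\varrho-1\in(0,1)$. After shrinking $A$, we may suppose that no point admits a good move in $a$ and $\alpha$ alone. This has three consequences.

First, $W_z\cap C_z(a)\subseteq C_z(a,\alpha,\varphi)$. Otherwise, by convexity and the integrality of the slopes, decreasing $\alpha$ would lower $\ell$ at rate at least $1$, and it lowers $L$ only at rate $\theta$. So the space $\mathcal L^+$ of the plain body vanishes on the graph of $\overline\varphi$.

Secondly, $3t_2-a\le E$, so that $U$ equals its second form. To see this, suppose that $a<3t_2$. An element of $\mathcal L^+$ is determined by its non-constant part on side $2$, so $\dim\mathcal L^+\le2$. Increasing $a$ raises $\ell$ at rate at most $\dim\mathcal L^+$. If $3t_2-a>E$, it would raise $L$ at rate $2+\theta$.

Thirdly, increasing $a$ always raises $L$ at rate at least $\frac32$. So $\dim\mathcal L^+=2$ whenever $\omega>0$.

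Put $\ell'=\ell-X-\theta T$. The failure of \eqref{caseII}, the bound \eqref{marg2} and Case I give respectively
\begin{align}
\ell'&<(1-\theta)S+\theta(d-D)-\vartheta',\label{fail}\\
\ell'&\ge\theta T^+,\label{low1}\\
\ell'&\ge(1-\theta)\min(S_1,S_2)-\tfrac52\theta E.\label{low2}
\end{align}
We call the maximiser \emph{tame} if $n\ge4$ and $S\le3\omega$, or if $n\le3$ and $S-\vartheta'\le2\omega$.

\subsubsection{Maximisers which are not tame}
Here $S>2\omega_+$, so \eqref{S1} gives $D\ge\frac52E$. The inequality $3t_2-a\le E$ reads $\omega+3(t_2-1)\le E$. In particular $\omega\le E$ and $S\le1$. Since $S=1+\frac12\omega-\frac12(t_2-1)-\frac32E$, we have
\begin{equation}\label{S2}
S_2=\tfrac32S-\tfrac54\omega-\tfrac34(t_2-1)+\tfrac12E\ge\tfrac32S-\omega+\tfrac14E\ge\tfrac32S-\tfrac34\omega.
\end{equation}
In each of the following three cases a convex combination of \eqref{low1} and \eqref{low2} contradicts \eqref{fail}.

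\emph{Let $n\le3$.} Then $\omega<\frac25$, so \eqref{S1} and \eqref{S2} give $\frac23\min(S_1,S_2)\ge S-\frac15$. Use the weights $\frac13,\frac23$, together with $T^+\ge3d$ and $D\ge\frac53E$.

\emph{Let $n\ge4$ and $E\ge\frac25$.} As $\omega<S/3$, we get $S<\frac{12}{25}$ and $\omega<\frac4{25}$ from \eqref{S1}. Hence $\min(S_1,S_2)\ge\frac43S$. Use the weights $\frac14,\frac34$, together with $T^+\ge4d-E$ and $D\ge\frac{17}8E$.

\emph{Let $n\ge4$ and $E<\frac25$.} From $\omega<S/3$ and $S\le1$ we get $\min(S_1,S_2)\ge\frac54S$. Also
\[
T^+\ge5d-2E-t_2\ge5d-\tfrac13(3+7E-\omega).
\]
With the weights $\frac15,\frac45$ we therefore need $D\ge2E+\frac1{15}(3+7E-\omega)$, that is, $14\omega+22E\le12$. This holds because \eqref{S1} gives $\omega<\frac25-\frac35E$.

\subsubsection{Tame maximisers: isolated points}
Now $\omega>0$ and Lemma~\ref{unique} applies. Before normalisation $\omega\ge\gamma/3$, so $j+2\le N_0$. Comparing \eqref{fail} and \eqref{low1} gives
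\[
\theta(S+D+T^+-d)<S-\vartheta'.
\]
The quantity $D+T^+-d$ is at least $2d$. If $n\ge4$ it is at least $3d$, because $3t_2-a\le E\le D$. By tameness it is therefore at least $j(S-\vartheta')$, and so
\[
\theta(j+1)\le1.
\]
At an isolated point take $\Delta t_1=\Delta t_2=\Delta a=-1$ and $\Delta\alpha=-(j+2)$. By \eqref{E2}, $\Delta E\le-2$, so that $\Delta U\ge2$ and $\Delta V\ge2$. Hence $\Delta L\ge2-\theta(j+1)\ge1$.

By \eqref{degree}, the only coordinates which can contribute positively to \eqref{derivative} are the two quadratic coefficients of $F_\w$. They are dependent on $\mathcal L^+$. So $\Delta\ell\le1$, and the move is good.

\subsubsection{Tame maximisers: the remaining points}
Let $z$ not be isolated. We return to unnormalised exponents. After an affine substitution in $\zeta$ over $\OO$, we may assume that $\overline\varphi(\xi)=\xi$. Then $\mathcal L^+$ is spanned by $\xi-\zeta$ and $\xi^2-\zeta^2$. By Lemma~\ref{invariance}, $\Omega$ is spanned by $(1,1)$ and $\xi-\zeta\in\mathcal L^-$. So $W_z\cap C_z(a)$ has a basis $\w_1,\dots,\w_r$ with
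\[
v(\w_1)>0,\qquad g_{\w_1}=\xi-\zeta,\qquad g_{\w_2}=\xi^2-\zeta^2,\qquad g_{\w_i}=0\quad(i\ge3).
\]
Let $\tilde\varphi=\varphi+K^{-d}P$, where $P$ is a lift of $r_{\w_1}$ of the same degree. Denote restrictions to $\tilde\varphi$ by a tilde. Then
\[
\tilde r_{\w_1}=0,\qquad\tilde r_{\w_2}=r_{\w_2}-2\xi r_{\w_1},\qquad\tilde r_{\w_i}=r_{\w_i}\quad(i\ge3).
\]
We claim that these polynomials are all constant.

Take $z'\in A$ at a very small positive distance $\delta$, with coordinates $(Z_x,Z_y)$. Then $W_{z'}=W_z$, and $W_z\cap C_{z'}(a)$ lies in the body of $z'$. If $Z_x-Z_y\notin\OO$, the vector $\w_1/(Z_x-Z_y)$ would give the element $1$ of $\mathcal L^+$ at $z'$. This is impossible, since $1$ vanishes on no curve. So $Z_x-Z_y\in\OO$ and $v(Z_x)=-\delta$. It follows that the vectors
\[
\w_1,\quad\w_2-2Z_x\w_1,\quad\w_3,\ \dots,\ \w_r
\]
lie in $C_{z'}(a)$. Their polynomials $F$ therefore have valuation at least $\alpha$ at the point $(Z_x,\zeta')$ of the curve of $z'$.

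At the point $(Z_x,\tilde\varphi(Z_x))$ the value of $F_{\w_1}$ has valuation at least $\alpha+\delta$, because $\tilde r_{\w_1}=0$ and $\delta$ is small. Comparing the two values of $F_{\w_1}$ gives $v(\zeta'-\tilde\varphi(Z_x))\ge d$. Hence $v(\tilde R_{\w_i}(Z_x))\ge\alpha$ for every $i$. But if $\tilde r_{\w_i}$ had degree $k\ge1$, this valuation would be $\alpha-k\delta$ for small $\delta$. This proves the claim.

By \eqref{degree}, the constancy of $\tilde r_{\w_2}$ forces $\deg r_{\w_1}\le j+1$. As $j\omega\le d$, the polynomial $\tilde\varphi$ is a curve. Both sides are fixed, so \eqref{E} and Lemma~\ref{extend} give a good move.

We have reached a contradiction in all cases. This proves \eqref{caseII}, and with it Case~II.

\subsection{Establishing Case III}
If $a-E\le X_1$, then \eqref{marg} suffices. Otherwise $E<3t_1-a\le a-t_2$, which gives $U\ge a-E$. For $\varrho>1$ the claim then follows from Case~II, since $V\ge2U$.

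So a maximiser has $\varrho<1$ and $a<3t_1$. It also has $t_1>t_*$, since $\ell\ge0$. Take $\mu_i=2$ on the fixed sides in (M1), and $\mu=2$ in (M2)(ii),(iii). Each basic move then has $\Delta\ell\le0$ and $\Delta(a-E-\ell)\ge0$. As $\varrho<1$, it is good. This proves Case~III.

\subsection{Completing the proof}
Suppose that Proposition~\ref{pairs} fails. By the pigeon-hole principle there is a set $A\subseteq\mathcal X\times\mathcal X$ on which $1\le R=K^{s+o(1)}$, with $H+s>\kappa+\vartheta$. Take $t_x=t_y=t$ and $a=2t$, and let $W_z$ be the span of the vectors counted by $R(z)$. This gives a plain configuration with $E=2t-H$.

The counted vectors lie in $K\cdot C_z(a)$. A symmetric convex body whose lattice points span the space contains at most a constant times its volume divided by the covolume. Hence
\[
0\le s\le r-\ell=\varrho\kappa-\ell.
\]
If $\varrho<1$, Case III gives $0\le s\le\varrho(\kappa+\vartheta-H)$, and so $H+s\le\kappa+\vartheta$.

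If $\varrho>1$, then $\ell\ge2t\varrho-E-\vartheta$. For $E\le t$ this is Case~II, and for $E>t$ it follows from \eqref{marg} with $X=t$ and $T=3t$. Since $\kappa\le2t$, we obtain
\[
s\le\varrho(\kappa-2t)+E+\vartheta\le\kappa+\vartheta-H.
\]
Both conclusions contradict the choice of $A$. \qed

\end{document}
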